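# Infinite cycles in the interchange process on groups of superpolynomial growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the interchange process on any Cayley graph of a finitely generated group that is not virtually nilpotent has infinite cycles at every sufficiently large time. This verifies, for these groups, the natural extension of a conjecture of Tóth (1993). The conclusion was previously known for trees and for $\mathbb Z^d$ with $d\ge5$. Our result also covers groups of polynomial growth of degree at least $1000$, and the time threshold can be taken to depend only on the degree of the graph. We also show that finite Cayley graphs of small diameter have cycles of polynomial length. The main step is a criterion for long cycles that uses nothing about the group except a lower bound on its volume growth.

## 1 Introduction

In the **interchange process** on a bounded degree graph, one particle is placed at each vertex, and each edge swaps the particles at its endpoints at the times of an independent Poisson process of rate one. The positions of the particles at time $\beta$ define a random permutation $\pi_\beta$. We write $\mathcal C_o$ for the cycle of $\pi_\beta$ containing the vertex $o$. When $\beta$ is small every cycle is finite, because each cycle lies in a cluster of a subcritical percolation process.

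Tóth [T] related the cycles of $\pi_\beta$ to the quantum Heisenberg ferromagnet, and conjectured that infinite cycles appear on $\mathbb Z^d$ when $d\ge3$ and $\beta$ is large. The same question has been studied on other transient graphs since the work of Angel [A]. For Cayley graphs it takes the following form.

**Conjecture 1.1 (after Tóth).** *On every transient Cayley graph, $\pi_\beta$ has infinite cycles almost surely for all sufficiently large $\beta$.*

Infinite cycles were found on regular trees by Angel [A] and Hammond [H1, H2], and on $\mathbb Z^d$ with $d\ge5$ by Elboim and Sly [ES]. Macroscopic cycles are known to appear on the complete graph [S], the Hamming graph [AKM] and sparse random graphs [P, K]. Spontaneous magnetization for the related quantum model on $\mathbb Z^d$, $d\geq3$, was recently announced in [O].

The proofs for trees use the absence of cycles in the graph, and the proof for $\mathbb Z^d$ uses Euclidean geometry and a coupling with Brownian motion. Since the model is not monotone in the graph, one cannot transfer these results by finding a tree or a lattice as a subgraph. To our knowledge the conjecture was open even for nonamenable groups, and was not known for any group of intermediate growth.

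Our main result proves the conjecture outside a class of virtually nilpotent groups of bounded dimension. We write $B(r)$ for the ball of radius $r$ around the identity $o$.

**Theorem 1.2.** *For each $\Delta$ there exists $\beta_0=\beta_0(\Delta)$ such that the following holds. Let $G$ be an infinite Cayley graph of degree at most $\Delta$ for which $|B(r)|$ is not $O(r^{999})$. Then for every $\beta\ge\beta_0$,*
$$\mathbb P(|\mathcal C_o|<\infty)\le 2\beta^{-50},$$
*and $\pi_\beta$ has infinite cycles almost surely.*

By Gromov's theorem [G], this applies to every Cayley graph of every finitely generated group that is not virtually nilpotent.

### 1.1 About the proof

We follow the strategy used for percolation by Hutchcroft and Tointon [HT], who built on [DGRSY]. One first proves a criterion that needs only high-dimensional growth and has constants depending only on the dimension and the degree. One then uses the finitary structure theory of transitive graphs to verify the criterion at every scale below the one at which the graph becomes nilpotent.

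The criterion itself requires a new argument. The cycle of $o$ is traced by a self-interacting walk $X$, and we bound the probability that $X_t=y$ by induction on $t$.

- In Section 3 we show that a trajectory with no self-contacts at long time separations is extremely unlikely to end at a prescribed vertex. The bound comes from volume growth and is much stronger than the induction hypothesis.
- In Section 4 we show that *every* trajectory passes many points from which an independent walk could escape the whole trajectory.
- In Section 5 we reveal the end of the trajectory first, working backwards from $y$. The forward walk takes one of its chances to escape, but must then return to the revealed part. By Section 3 it needs a self-contact to do so. Since we may choose where the revealed part begins, there must be self-contacts in many disjoint time intervals. Their probabilities multiply, which closes the induction.
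- In Section 6 we apply the structure theory.

The idea of an induction on scales in which the walk repeatedly escapes its past is due to Elboim and Sly [ES]. Elboim and Kozma [EK] used a capacity estimate for a related purpose in their work on once-reinforced random walk.

### 1.2 Further results

Given $d\ge1$, $c>0$ and $R\in[1,\infty]$, consider the volume growth condition
$$|B(r)|\ge cr^d\qquad\text{for every integer }1\le r\le R.\tag{VG}$$
Our criterion is as follows. The graph may be finite or infinite.

**Theorem 1.3.** *For each $\Delta$, $d\ge1000$ and $c>0$ there exists $\beta_0=\beta_0(\Delta,d,c)$ such that if $G$ is a Cayley graph of degree at most $\Delta$ satisfying* (VG) *and $\beta\ge\beta_0$, then*
$$\mathbb P(|\mathcal C_o|=n)\le(\beta n)^{-d/20}\qquad\text{whenever }1\le n\le R/\beta.$$

**Theorem 1.4.** *For each $\Delta$ there exists $\beta_0$ such that if $G$ is a Cayley graph of a finite group $\Gamma$, with degree at most $\Delta$ and diameter at most $|\Gamma|^{1/1000}$, then for every $\beta\geq\beta_0$,*
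$$\mathbb P\bigl(|\mathcal C_o|\le|\Gamma|^{1/1000}/\beta\bigr)\le2\beta^{-50}.$$

### 1.3 Further discussion and remarks

**Remark 1.5.** We do not prove Conjecture 1.1 in full: our method says nothing about growth degrees between $3$ and $999$. The threshold has not been optimized, but we lose polynomial factors in several places and cannot approach dimension three. The treatment of nilpotent groups in [HT] relies on monotonicity and has no evident analogue here.

**Remark 1.6.** We use the group structure to translate pieces of a trajectory. We do not treat transitive graphs that are not Cayley graphs.

### 1.4 Notation

Throughout, $G$ is the Cayley graph of a group $\Gamma$ with respect to a finite symmetric generating set $S$ not containing $o$, with edges $\{x,xs\}$. In Sections 2–5 we assume that $|S|=\Delta$ and that (VG) holds with $d\ge1000$ and $c\le1$. We set
$$\kappa=d/20\ge50,\qquad p=e^{-\Delta}/8.$$
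The letter $C$ denotes constants depending only on $\Delta,d,c$, and *large* means larger than such a constant. We always take $\beta$ to be large.

## 2 Background on the cyclic walk

Let $\mathbb T=\mathbb R/\beta\mathbb Z$, and let $\omega$ be a Poisson process on $E(G)\times\mathbb T$ with Lebesgue intensity. Its points are called **bars**. We ignore the null events that two bars have the same time coordinate or that a bar has a prescribed time coordinate.

The **line** from $z=(x,\theta)\in\Gamma\times\mathbb T$ is the right-continuous path $X^z:\mathbb R\to\Gamma$ with $X^z_0=x$ that crosses an incident edge $e$ at time $u$ exactly when $(e,\theta+u)$ is a bar. The maps
$$\Phi_u(z)=(X_u^z,\theta+u)$$
form a one-parameter group of bijections of $\Gamma\times\mathbb T$. We also identify a line with the points $\Phi_u(z)$ it visits. Its **period** is the least $u>0$ with $\Phi_u(z)=z$, or $\infty$ if there is none.

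Write $X=X^{(o,0)}$ and let $\zeta$ be its period, so that $\zeta=\beta|\mathcal C_o|$. The map $u\mapsto\Phi_u(o,0)$ is injective on $[0,\zeta)$. On $[0,\beta]$, the path $X$ is a continuous-time simple random walk with rate one per edge. The law of $\omega$ is invariant under left translations and under rotations and reflections of $\mathbb T$. Our goal is to bound
$$f(u)=\sup_{y}\mathbb P(X_u=y,\ \zeta\ge u),$$
noting that
$$\mathbb P(|\mathcal C_o|=n)\le f(\beta n).\tag{2.1}$$

**Stationarity.** For each $u$, the process $(X_u^{-1}X_{u+v})_{v\in\mathbb R}$ has the same law and the same period as $X$. Indeed, let $\mathcal A$ be an event. By invariance, the probability that $X_u=x$ and that the configuration recentred at $(x,u)$ lies in $\mathcal A$ equals $\mathbb P(X_{-u}=x^{-1},\ \omega\in\mathcal A)$. Summing over $x$ gives $\mathbb P(\omega\in\mathcal A)$.

In particular, the number of jumps in any unit time interval is Poisson with mean $\Delta$. Put $k(t)=\lceil\log t/\sqrt{\log\log t}\,\rceil$. Call a path **$t$-slow** if it jumps at most $k(t)$ times in $[j,j+1]$ for every integer $0\le j\le t$. For large $t$ we have
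$$\mathbb P(X\text{ is not }t\text{-slow})\le t^{-\kappa-10}\qquad\text{and}\qquad|B(2k(t)+2)|\le t.\tag{2.2}$$

**Locality and the Markov property.** A set $H\subseteq\Gamma\times\mathbb T$ **sees** the pair $(e,\theta)$ if $(v,\theta)\in H$ for an endpoint $v$ of $e$. A segment of a line is determined by the bars it sees, and it crosses all of them. Consequently, if two random configurations have the same law outside a fixed set $D$ of pairs, then the laws of their lines from $z$ up to time $h$ agree on the event that the line sees no pair of $D$ during $(0,h]$. We call this property *locality*.

After exploring finitely many line segments in turn, each up to a stopping time, the bars they do not see still form a Poisson process. This is the strong Markov property for stopping sets [Z].

Given a line segment $\alpha$, consider the configuration consisting of the bars crossed by $\alpha$ and a Poisson process on the pairs not seen by $\alpha$. Let $K_\alpha$ be the law of the line from the final point of $\alpha$ in this configuration. Then $K_{X[0,u]}$ is the conditional law of the future of $X$ given $X[0,u]$.

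**Exploring from both ends.** Fix $0\le s<t$ and $y\in\Gamma$. First reveal the line arriving at $(y,t)$, going backwards for time $t-s$, and then reveal $X$. Let $(\mathcal F^s_u)_{u\ge0}$ be the resulting filtration. The revealed set is
$$H^s_u=\{\Phi_{-v}(y,t):0<v\le t-s\}\cup\{\Phi_v(o,0):0\le v\le u\}.$$

Let $\sigma$ be a finite stopping time, write $H=H^s_\sigma$, and let $\tilde\omega$ be an independent copy of $\omega$. Let $\omega'$ equal $\tilde\omega$ on the pairs seen by $H$ and equal $\omega$ elsewhere. The **fresh line** $Y$ at time $\sigma$ is the line from $\Phi_\sigma(o,0)$ in $\omega'$. Its **return time** is
$$\rho=\inf\{u>0:(Y_u,\sigma+u)\in H\}.$$
This infimum is attained whenever it is positive and finite.

**Lemma 2.1.** *Conditionally on $\mathcal F^s_\sigma$, the configuration $\omega'$ has the law of $\omega$. The return time $\rho$ is at most the period of $Y$, and $Y_u=X_{\sigma+u}$ for $0\le u<\rho$. For each $h\ge0$, the event $\{\rho\le h\}$ is determined by $\mathcal F^s_{\sigma+h}$ and $\tilde\omega$.*

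*Proof.* The first claim is the Markov property. The second holds because $Y$ starts in $H$.

The paths $Y$ and $X_{\sigma+\cdot}$ can only separate at a bar seen by $H$. If $Y$ meets such a bar of $\tilde\omega$ while outside $H$, it jumps into $H$. A bar of $\omega$ seen by $H$ has been crossed by a revealed segment, say from $v$ to $w$ at time $\theta$. Then $H$ contains $(w,\theta)$ and the points just below $(v,\theta)$, so $Y$ cannot meet this bar without entering $H$. This proves the third claim.

It also identifies $\rho$ as the first $u>0$ at which the vertex $v=X_{(\sigma+u)-}$ either satisfies $(v,\sigma+u)\in H$ or meets a bar of $\tilde\omega$ seen by $H$. This gives the last claim. ∎

## 3 Paths with short memory

In this section we show that trajectories with only short-range self-interactions are widely spread. Fix a large integer $m\le R$ and put $L=m^2$.

A path $\gamma$ is **avoiding** on an interval if $\operatorname{dist}(\gamma_u,\gamma_v)\ge2$ whenever $u,v$ lie in that interval and $|u-v|\ge m$. Given a time $w$, define the recent past and near future of $\gamma$ by
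$$a(u)=\gamma_w^{-1}\gamma_{w-u},\qquad b(v)=\gamma_{w+1}^{-1}\gamma_{w+1+v}\qquad(0\le u,v\le m).$$
The pair $(a,b)$ is **compatible** if
$$\operatorname{dist}(a(u),s\,b(v))\ge3\qquad\text{whenever }s\in S\cup\{o\}\text{ and }u+v\ge\beta-1.$$
The time $w$ is **free** if $(a,b)$ is compatible and $\gamma$ jumps at most once in $[w,w+1]$. The path is **flexible** if its free times in $[m,L-m-1]$ have Lebesgue measure at least $pL$. Flexibility depends only on $\gamma[0,L]$.

**Proposition 3.1.** *For every $n\ge L$ and $y\in\Gamma$,*
$$\mathbb P(X_n=y,\ X\text{ is flexible and is avoiding on }[0,n])\le Cm^{-d/2}.$$

We need two lemmas. The first is a standard consequence of the methods of Nash and of Coulhon and Saloff-Coste [CSC]. Similar estimates were applied to percolation in [RY].

**Lemma 3.2.** *Let $1\le N\le R$, let $\xi_1,\dots,\xi_N$ be independent and uniform on $S\cup\{o\}$, and let $g_0,\dots,g_N,y\in\Gamma$. Then*
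$$\mathbb P(g_0\xi_1g_1\cdots\xi_Ng_N=y)\le CN^{-d/2}.$$

*Proof.* For a probability measure $\nu$ on $\Gamma$, let $\nu^g$ be its image under right multiplication by $g$, and put $\varepsilon=\max_{s\in S}\|\nu^s-\nu\|_2$. The average $\nu'$ of $\nu^s$ over $s\in S\cup\{o\}$ satisfies
$$\|\nu'\|_2^2=\|\nu\|_2^2-\frac1{2(\Delta+1)^2}\sum_{s,s'}\|\nu^s-\nu^{s'}\|_2^2\le\|\nu\|_2^2-\frac{\varepsilon^2}{(\Delta+1)^2}.$$

For $g\in B(r)$ we have $\|\nu^g-\nu\|_2\le r\varepsilon$. Averaging over $g$ gives $\|\nu\|_2\le r\varepsilon+|B(r)|^{-1/2}$. Hence, if $r\le R$ and $\|\nu\|_2^2\ge4/(cr^d)$, then
$$\|\nu'\|_2^2\le\Bigl(1-\frac1{4(\Delta+1)^2r^2}\Bigr)\|\nu\|_2^2.$$

Right multiplication by $g_i$ preserves norms. Induction over $r=1,2,4,\dots\le R$ therefore shows that after $Cr^2$ factors the squared norm is at most $4/(cr^d)$. Thus the laws of both halves of the product have squared norm at most $CN^{-d/2}$, and Cauchy–Schwarz completes the proof. ∎

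**Lemma 3.3.** *Let $\alpha$ be a line segment of duration $m$ ending at time $w$, and continue it with law $K_\alpha$. Let $\eta$ and $b$ be the increments over $[w,w+1]$ and $[w+1,w+m+1]$, each translated to start at $o$. On the event that $w$ is free, the law of $(\eta,b)$ agrees with the product of the laws of $X[0,1]$ and $X[0,m]$.*

*Proof.* Two of the three pieces can see a common pair after their junction only if they come within distance one at times differing by a positive multiple of $\beta$.

Suppose that $w$ is free, and translate so that $\alpha$ ends at $o$. Then $\eta$ takes values in $\{o,s\}$ for some $s\in S\cup\{o\}$, and the last piece is $s\,b$. Compatibility rules out such a meeting of the first and last pieces. Its cases $v=0$ and $u=0$ rule out a meeting of $\eta$ with the first and last piece respectively. The claim follows by applying locality to $\eta$ and then to $b$. ∎

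*Proof of Proposition 3.1.* For $r\in[m,2m+1)$ put $w_j=r+j(m+1)$. Let $N_r<m$ be the number of free times among those $w_j$, $j\ge0$, that are at most $L-m-1$. A flexible path has $\int N_r\,dr\ge pm^2$, so that $N_r\ge pm/4$ for at least a proportion $p/4$ of the values of $r$. By Fubini's theorem it suffices to bound, for each fixed $r$,
$$\mathbb P(X_n=y,\ X\text{ is avoiding on }[0,n],\ N_r\ge pm/4).\tag{3.1}$$

Define a process $Z$ that forgets its distant past. Let $Z[0,w_0]$ have the law of $X[0,w_0]$. Given $Z[0,w_j]$, generate $Z[w_j,w_{j+1}]$ using the kernel $K_{Z[w_j-m,w_j]}$.

The configurations defining this kernel and the corresponding kernel for $X$ have the same law outside the pairs seen during $[0,w_j-m]$. An avoiding path sees none of these pairs after time $w_j$. By locality, the laws of $X[0,n]$ and $Z[0,n]$ agree on avoiding paths. Thus (3.1) is at most $\mathbb P(Z_n=y,\ N_r\ge pm/4)$, where $N_r$ is now computed for $Z$.

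Let $\eta_j$ and $b_j$ be the translated increments of $Z$ over $[w_j,w_j+1]$ and $[w_j+1,w_{j+1}]$, and let $b_{-1}$ be the translated increment over $[w_0-m,w_0]$. The law of $(\eta_j,b_j)$ given the past depends only on $b_{j-1}$. The $\eta_j$ are therefore independent given $Z[0,w_0]$ and all the $b_j$. Moreover, whether $w_j$ is free depends only on $(b_{j-1},\eta_j,b_j)$.

Condition further on the set $J$ of indices counted by $N_r$, and on $\eta_j$ for $j\notin J$. By Lemma 3.3, the $\eta_j$ with $j\in J$ are independent unit-time simple random walks, each conditioned to jump at most once. Their endpoints are uniform on $S\cup\{o\}$. Hence $Z_n$ is a product of the form in Lemma 3.2 with $N=N_r$, and the claim follows. ∎

We also record the base case of our induction.

**Lemma 3.4.** *There is a constant $u_0$ such that $f(u)\le u^{-\kappa}$ whenever $u_0\le u\le\min\{\beta,R\}$.*

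*Proof.* Up to time $\beta$ the unit-time increments of $X$ are independent, and each has at most one jump with probability at least $e^{-\Delta}$. Except with probability $Ce^{-u/C}$, at least $u/C$ of the first $\lfloor u\rfloor$ increments have this property. Conditioning on which ones do, and on all the remaining increments, Lemma 3.2 gives $f(u)\le Cu^{-d/2}$. ∎

## 4 Escaping from a trajectory

In this section and the next we fix $t\in(\beta,R]$ and assume the induction hypothesis
$$f(u)\le u^{-\kappa}\qquad\text{for every }u_0\le u\le\lceil t\rceil-1.\tag{IH}$$
We take
$$m=\lceil t^{1/8}\rceil,\qquad L=m^2,\qquad k=k(t).$$
Since $t>\beta$, both $t$ and $m$ are large.

### 4.1 Consequences of the induction hypothesis

The following estimates hold, by invariance, for the line from any starting point.

**Lemma 4.1.**

1. $\mathbb P(\zeta\le\lceil t\rceil-1)\le2\beta^{-\kappa}$.
2. *If $U\subseteq\Gamma$ and $|U|\le t^2$, then $\mathbb P(X_u\in U\text{ for some }m\le u\le\min\{t,\zeta\})\le t^{-3}/2$.*
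3. $\mathbb P(X\text{ is not avoiding on }[0,\min\{t,\zeta\}])\le t^{-3}/2$.
4. *Each fixed time is free with probability at least $4p$.*

*Proof.* The first item follows by summing (2.1). For the next two, note that
$$\sum_{n=m-1}^{\lceil t\rceil-1}f(n)\le Cm^{-49}\le Ct^{-49/8}.\tag{4.1}$$

Suppose that $X$ is $t$-slow. If the event in (2) occurs at time $u$, then $n=\lceil u\rceil-1$ satisfies $\zeta\ge n$ and $\operatorname{dist}(X_n,U)\le k$. At most $t^3$ vertices lie within distance $k$ of $U$, so (2) follows from (2.2) and (4.1).

If the event in (3) occurs at times $u<v$, put $i=\lfloor u\rfloor$ and $j=\lceil v\rceil-1$. Then $j-i\ge m-1$, $\zeta\ge j-i$ and $\operatorname{dist}(X_i,X_j)\le2k+1$. By stationarity, the last two conditions hold with probability at most $tf(j-i)$. Summing over $i$ and $j$ proves (3).

For (4), by stationarity and Lemma 3.3 it suffices to show that an independent backward line $a$ and forward line $b$ are compatible with probability at least $1/2$. By (1), both have period greater than $m$ except with probability $4\beta^{-\kappa}$.

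Suppose that compatibility fails at $(u,v)$. Put $i=\lfloor u\rfloor$, $j=\lfloor v\rfloor$ and $n=\max\{i,j\}$, so that $(\beta-3)/2\le n\le m$. Unless one of the two lines is not $n$-slow, we have
$$\operatorname{dist}(a(i),s\,b(j))\le2k(n)+2\quad\text{for some }s\in S\cup\{o\}.$$
Condition on the line evaluated at the smaller of the two times. This event, together with the condition on the periods, then has probability at most $(\Delta+1)nf(n)$. There are $2n+1$ pairs $(i,j)$ for each $n$, so the probability of incompatibility is at most
$$4\beta^{-\kappa}+\sum_{n\ge(\beta-3)/2}(2n+1)\bigl((\Delta+1)n^{1-\kappa}+2n^{-\kappa}\bigr)\le\frac12.\qquad∎$$

### 4.2 Every trajectory has many exits

For $z\in\Gamma\times\mathbb T$ and $H\subseteq\Gamma\times\mathbb T$, define the **escape probability**
$$\operatorname{esc}(z,H)=\mathbb P(\text{the line from }z\text{ is flexible and stays outside }H\text{ during }(0,L]).$$

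Let $\gamma:[0,t)\to\Gamma$ be a deterministic, right-continuous, $t$-slow nearest-neighbour path for which $u\mapsto(\gamma_u,u)\in\Gamma\times\mathbb T$ is injective. Let $A$ be the image of this map. Cutting at the integer times and the jump times partitions $A$ into at most $(k+1)(t+1)\le t^2$ **cells**. Each cell has the form $\{v\}\times[\theta,\theta+h)$ with $h\le1$.

**Proposition 4.2.** *There are starting times of cells $r_1<\dots<r_M$, with $M\ge t/m^4$ and $r_{i+1}>r_i+L+2$, such that*
$$\operatorname{esc}\bigl((\gamma_{r_i},r_i),H\bigr)\ge m^{-2}$$
*for every $i$ and every $H\subseteq A$ that meets the cell starting at $r_i$ in at most its initial point.*

*Proof.* We use a last-exit decomposition. For a point $q$, let $D_q$ be the event that the line from $q$ stays outside $A$ during $[0,L]$ and its free times in $[m,L-m-2]$ have measure at least $pL$.

A **departure** from the cell $I=\{v\}\times[\theta,\theta+h)$ is a point $q$ for which $D_q$ holds and which is of one of two kinds:

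- $q=(v,\theta+h)$; or
- $q=(w,\theta+u)$, where $0<u<h$ and $(vw,\theta+u)$ is a bar.

Let $N_I$ be the number of departures from $I$.

*Step 1: there are many departures.* Consider the line from a point $z\in A$. By Lemma 4.1(4), its free times in $[2m,L-m-2]$ have expected measure at least $2pL$. They therefore have measure at least $pL$ with probability at least $p$. By Lemma 4.1(1) and (2), the line stays outside $A$ during $[m,m+L]$ except with probability $2\beta^{-\kappa}+t^{-3}\le p/2$.

When both events hold, put $u=\sup\{u'<m:\Phi_{u'}(z)\in A\}$. Then $\Phi_u(z)$ is a departure. The set of $z$ giving rise to a particular departure $q$ lies in $\{\Phi_{-u}(q):0\le u\le m\}$, which has length at most $m$. Since $A$ has length $t$,
$$\sum_I\mathbb EN_I\ge\frac{pt}{2m}.\tag{4.2}$$

*Step 2: a departure can be reached from the start of its cell.* Let $E_I$ be the event that the line from $(v,\theta)$ first leaves $I$ at a departure from $I$. We claim that
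$$\mathbb P(E_I)\ge e^{-\Delta}\,\mathbb EN_I.\tag{4.3}$$
Let $\mathbb P_{u,w}$ be the law of $\omega$ with the bar $(vw,\theta+u)$ added. The Mecke formula [LP, Theorem 4.1] gives
$$\mathbb EN_I=\mathbb P(D_{(v,\theta+h)})+\sum_{w\sim v}\int_0^h\mathbb P_{u,w}(D_{(w,\theta+u)})\,du.$$

The line from $(v,\theta)$ reaches the top of $I$ without jumping with probability $e^{-\Delta h}$. The conditional law of $\omega$ is then obtained by deleting all bars seen by $I$. The line instead leaves $I$ along $(vw,\theta+u)$ with density $e^{-\Delta u}$. The conditional law is then obtained from $\mathbb P_{u,w}$ by deleting the bars seen by $I$ before time $\theta+u$.

A line that stays outside $A$ crosses no bar seen by $I$. Hence $D_q$ is preserved by these deletions, and (4.3) follows term by term.

*Step 3: counting.* Call $I$ **rich** if $\mathbb P(E_I)\ge m^{-2}$. By (4.2) and (4.3) we have $\sum_I\mathbb P(E_I)\ge4p^2t/m$. The cells that are not rich contribute at most $(k+1)(t+1)/m^2\le2p^2t/m$. Thus there are at least $2p^2t/m$ rich cells.

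At most $(k+1)(L+4)$ cells start in any time interval of length $L+2$. Since $k=t^{o(1)}$, a greedy selection gives at least $t/m^4$ rich cells whose starting times are separated as required.

Finally, on $E_I$ the line from the start of $I$ stays in $I$ for time at most one and then stays outside $A$ for time $L$. It is flexible by the definition of $D_q$. This gives the bound on the escape probability. ∎

## 5 Long cycles from volume growth

In this section we carry out the induction step and deduce Theorem 1.3.

**Proposition 5.1.** *If $t\in(\beta,R]$ and* (IH) *holds, then $f(t)\le t^{-\kappa}$.*

*Proof.* Fix $y\in\Gamma$. For an integer $s<t$, call a time $u\in[0,s)$ **$s$-promising** if

- $u$ is an integer or a jump time of $X$;
- the projection of $H^s_u$ to $\Gamma$ has at most $t^2$ vertices; and
- $\operatorname{esc}(\Phi_u(o,0),H_u^s)\ge m^{-2}$.

For integers $0\le a<s<t$ we define a sequence of **$(s,a)$-trials**. Let $\sigma_1$ be the first $s$-promising time that is at least $a$, and let $\sigma_{i+1}$ be the first one after $\sigma_i+L$. These are stopping times for $\mathcal F^s$, and at most $t$ of them exist.

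With each trial we associate a fresh line $Y$ and return time $\rho$, using a separate independent configuration $\tilde\omega$ for every triple $(s,a,i)$. The trial **succeeds** if $\rho>L$ and $Y$ is flexible.

We first bound the probabilities of three exceptional events.

**Too many failures.** Let $\mathcal B_1$ be the event that, for some $(s,a)$, the first $m^3$ trials exist and all fail. By Lemma 2.1, the outcome of a trial is determined by the time the next one starts. Each trial therefore succeeds with conditional probability at least $m^{-2}$ given the preceding outcomes. Hence
$$\mathbb P(\mathcal B_1)\le t^2e^{-m}.$$

**A return without self-contact.** Let $\mathcal B_2$ be the event that some trial succeeds, has $\rho\le t$, and has $Y$ avoiding on $[0,\rho)$.

For such a trial put $n=\lceil\rho\rceil-1\ge L$. If $Y$ is $t$-slow, then $Y_n$ lies within distance $k$ of the projection of the revealed set. There are at most $t^3$ such vertices, and they are determined at the start of the trial. By Proposition 3.1 and (2.2), each trial contributes at most $Ct^4m^{-d/2}+t^{-\kappa-10}$. There are at most $t^3$ trials in all and $m^{-d/2}\le t^{-5\kappa/4}$, so
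$$\mathbb P(\mathcal B_2)\le Ct^{7-5\kappa/4}+t^{-\kappa-7}\le t^{-\kappa-1}.$$

**Many separate defects.** Put $s_*=\lceil t\rceil-1$ and $K=\lceil\kappa\rceil+2$. For integers $a<b\le s_*$, let $\mathcal D(a,b)$ be the event that some $(s_*,a)$-trial, starting at a time $\sigma\le b$, satisfies one of the following:

- $L<\rho\le b-\sigma$; or
- $\rho>b-\sigma$ and $Y$ is not avoiding on $[0,b-\sigma]$.

Since $\rho$ is at most the period of $Y$, Lemma 4.1(2) and (3) show that each trial does so with conditional probability at most $t^{-3}$. Thus $\mathcal D(a,b)$ has conditional probability at most $t^{-2}$ given $\mathcal F_a^{s_*}$ and the auxiliary configurations of all other sequences of trials. By Lemma 2.1, it is determined by $\mathcal F_b^{s_*}$ and the auxiliary configurations of the $(s_*,a)$-trials.

Let $\mathcal B_3$ be the event that there are integers $0\le b_0<\dots<b_K\le s_*$ such that $\mathcal D(b_j,b_{j+1})$ holds for every $j<K$. Conditioning successively and taking a union bound gives
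$$\mathbb P(\mathcal B_3)\le(t+1)^{K+1}t^{-2K}\le Ct^{-\kappa-1}.$$

**One of the three events must occur.** Suppose that $X_t=y$, that $\zeta\ge t$, that $X$ is $t$-slow, and that $\mathcal B_1$ does not occur. We show that $\mathcal B_2$ or $\mathcal B_3$ occurs.

Apply Proposition 4.2 to $\gamma=X[0,t)$, obtaining times $r_1,\dots,r_M$. Because $X_t=y$, for $u<s$ the set $H_u^s$ is the part of $A$ traced during $[0,u]\cup[s,t)$. If $r_i<s$, then the cell starting at $r_i$ ends by time $s$, so it meets $H^s_{r_i}$ only in its initial point. Hence every $r_i<s$ is $s$-promising.

Since $M\ge t/m^4>2Km^3$, we may define
$$a_j=\lfloor r_{jm^3+1}\rfloor\qquad(0\le j\le2K).$$
The interval $[a_j,a_{j+1}-L]$ contains $m^3$ of the times $r_i$, and these are more than $L$ apart. For any $s\ge a_{j+1}$, the first $m^3$ of the $(s,a_j)$-trials therefore exist and start in this interval. As $\mathcal B_1$ does not occur, we conclude that
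$$\text{some }(s,a_j)\text{-trial starts at a time }\sigma\in[a_j,a_{j+1}-L]\text{ and succeeds.}\tag{5.1}$$

Suppose first that $X$ is avoiding on some interval $[a_j,a_{j+1}]$. Apply (5.1) with $s=a_{j+1}$. The fresh line follows $X$ until time $\rho$, and the point $\Phi_s(o,0)$ was revealed at the outset. Hence $\rho\le s-\sigma$. It follows that $Y$ is avoiding on $[0,\rho)$, so $\mathcal B_2$ occurs.

Suppose instead that $X$ is avoiding on none of these intervals. For each $j<K$, apply (5.1) to the $(s_*,a_{2j})$-trials. The successful trial has $\sigma\le a_{2j+1}$ and $\rho>L$. Either $\rho\le a_{2j+2}-\sigma$, or $Y$ follows $X$ throughout $[a_{2j+1},a_{2j+2}]$ and so is not avoiding. In both cases $\mathcal D(a_{2j},a_{2j+2})$ holds. Since this is true for every $j<K$, the event $\mathcal B_3$ occurs.

Combining these bounds with (2.2) and using that $t$ is large, we obtain
$$\mathbb P(X_t=y,\ \zeta\ge t)\le t^{-\kappa-10}+t^2e^{-m}+Ct^{-\kappa-1}\le t^{-\kappa}.\qquad∎$$

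*Proof of Theorem 1.3.* We may assume that the degree is exactly $\Delta$, since only finitely many degrees are possible. Lemma 3.4 gives $f(t)\le t^{-\kappa}$ for $u_0\le t\le\min\{\beta,R\}$. By Proposition 5.1 and induction on $\lceil t\rceil$, the same bound holds for all $u_0\le t\le R$. The theorem follows from (2.1). ∎

## 6 Proofs of the main theorems

It remains to verify (VG) with a constant that does not depend on the graph. We use the following theorem of Tessera and Tointon [TT, Corollary 1.5], in the form stated in [HT, Theorem 5.2]. It builds on [BGT, BT].

**Theorem 6.1.** *For each integer $d\ge1$ there exist $c_1,C_1>0$ such that the following holds. If a connected, locally finite, vertex-transitive graph satisfies $|B(n)|\le c_1n^d$ for some $n\ge1$, then*
$$\frac{|B(n_2)|}{|B(n_1)|}\le C_1\Bigl(\frac{n_2}{n_1}\Bigr)^{d-1}\qquad\text{whenever }n\le n_1\le n_2.$$

Take $d=1000$ and put $c=\min\{1,c_1,1/(2C_1)\}$.

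*Proof of Theorem 1.2.* If $|B(n)|\le cn^{1000}$ for some $n$, then Theorem 6.1 gives $|B(r)|=O(r^{999})$, contrary to assumption. Hence (VG) holds with $R=\infty$. By Theorem 1.3, for $\beta\geq\beta_0(\Delta)$ we have
$$\mathbb P(|\mathcal C_o|<\infty)\le\sum_{n\ge1}(\beta n)^{-50}\le2\beta^{-50}<1.$$
The existence of an infinite cycle is an invariant event for the ergodic action of $\Gamma$ on $\omega$. It has positive probability, and hence probability one. ∎

*Proof of Theorem 1.4.* Let $D$ be the diameter. If $|B(n)|\le cn^d$ for some $1\le n\le D$, then Theorem 6.1 gives
$$|\Gamma|=|B(D)|\le C_1c\,nD^{d-1}\le D^d/2,$$
contrary to assumption. For $D\le r\le|\Gamma|^{1/d}$ we have $|B(r)|=|\Gamma|\ge r^d$. Thus (VG) holds with $R=|\Gamma|^{1/d}$, and the claim follows by summing the bound of Theorem 1.3 over $n\le R/\beta$. ∎
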